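\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\scri}{\mathscr I^+}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Multipole decay on Kerr]{Sharp decay of every multipole and complete late-time expansions on subextremal Kerr spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Teukolsky equation of any spin, including the scalar wave equation, outside a subextremal Kerr black hole. For smooth compactly supported data we find the leading late-time term of every multipole of the solution, with an explicit constant and an error bound that is uniform from the event horizon to null infinity. This proves the decay rates predicted by Barack and Ori for generic data, and those predicted by Hod, as corrected by Harms, Bernuzzi and Br\"ugmann, for data in a single multipole. We also show that the solution has a polyhomogeneous expansion to all orders throughout the exterior. The proof is a low frequency analysis of the resolvent. The flat part of the equation creates no singularity at zero frequency, the mass creates a branch cut, and the rotation carries this cut from one multipole to another.
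\end{abstract}

\maketitle

\section{Introduction}

This paper determines how fast each multipole of a massless field decays outside a rotating black hole. A multipole is the component of the field along a spin-weighted spherical harmonic $Y_{\ell m}$. On the Schwarzschild spacetime the multipoles evolve independently, and Price's law \cite{price} says that the $\ell$-th one decays like $t^{-2\ell-3}$ at a fixed radius. This is now a theorem \cite{hintz,aagrn,mzschw}. Rotation couples the multipoles. The slowly decaying low ones then feed the high ones, and the rate depends on the lowest multipole $k$ that the data excite. Table \ref{table} compares our result with what was known.

\begin{table}[h]
\begin{tabular}{|c|c|c|c|}
\hline
 & \textsc{Spin} & \textsc{Leading Term Found For} & \textsc{Rate at Fixed $r$}\\ \hline
\cite{hintz} & $0$ & $\ell=0$ & $t^{-3}$\\ \hline
\cite{aag} & $0$ & $\ell=0,1,2$ & $t^{-3},\ t^{-5},\ t^{-5}$\\ \hline
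\cite{mzkerr} & $0,\pm1,\pm2$ & $\ell=|s|$ & $t^{-2|s|-3}$\\ \hline
\cite{millet} & all & $\ell=|s|$ & $t^{-2|s|-3}$\\ \hline
\textbf{This paper} & all & all $\ell$ and all $k$ & $t^{-\ell-k-3}$\\ \hline
\end{tabular}
\medskip
\caption{Late-time asymptotics on rotating Kerr spacetimes}\label{table}
\end{table}

The form that Price's law should take on Kerr has a long history. Barack and Ori \cite{bo1,bo2,barack} predicted the rates for generic data, and Hod \cite{hod1,hod2} predicted them for data in a single multipole. Early simulations disagreed with one another. For the scalar field they eventually supported Hod's values \cite{zkb,bk}. For nonzero spin, Harms, Bernuzzi and Br\"ugmann \cite{hbb} found that his formula has to be changed in one family of cases, and Csuk\'as, R\'acz and T\'oth \cite{crt} questioned it in a few more. Formal expansions of the tail to high order are computed in \cite{cko,ckno}.

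On the rigorous side, the $t^{-3}$ upper bound for scalar waves follows from \cite{tataru,drs}, and Hintz \cite{hintz} found the leading term. For nonzero spin the leading term of the whole field was found by Ma and Zhang \cite{mzkerr}, for slow rotation or assuming a local energy estimate, and by Millet \cite{millet} in the full subextremal range. The work closest to ours is that of Angelopoulos, Aretakis and Gajic \cite{aag}, who treat the scalar multipoles $\ell\le 2$. In their Section 1.3 they state, without proof, the scalar rates for higher $\ell$ and for single multipole data, and they indicate that their method should extend to these. We prove the rates for every spin. We also compute the constants and show that they do not vanish, which is what makes the rates sharp. A second open question, raised in \cite{hintz}, is whether waves on Kerr have a full polyhomogeneous expansion. We obtain such an expansion, with remainders measured in the supremum norm.

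The main idea comes from Morgan's refinement \cite{morgan} of the argument in \cite{tataru}. She expands the zero resolvent far down in powers of $r^{-1}$ and observes that the flat multipole terms generate terminating series in the frequency. They create no singularity, so the decay rate is set by the first term that feels the long range part of the metric. In \cite{morgan} a long expansion is possible because the metric approaches the flat one quickly. Kerr approaches it only at the rate $r^{-1}$, and we use the high multipole order to make the long expansion possible.

\subsection{The Teukolsky Equation}
Fix $M>0$, $|a|<M$ and $s\in\frac12\mathbb Z$. Write $\Delta=r^2-2Mr+a^2=(r-r_+)(r-r_-)$ with $r_+>r_-$. We use ingoing Kerr coordinates $(v,r,\theta,\varphi)$ on $r\ge r_+$. The Boyer--Lindquist time is $t=v-r_*$, where $r_*'=(r^2+a^2)/\Delta$. On functions of spin weight $s$ the Teukolsky operator \cite{teuk} is
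\begin{gather*}
P=\Delta\p_r^2+\big((1-s)\Delta'+2(r^2+a^2)\p_v+2a\p_\varphi\big)\p_r+2(1-2s)r\p_v+2a\p_v\p_\varphi+\cC,\\
\cC=\cC_0-2ias\cos\theta\,\p_v+a^2\sin^2\theta\,\p_v^2,\qquad
\cC_0=\frac1{\sin\theta}\p_\theta\sin\theta\,\p_\theta+\frac{(\p_\varphi+is\cos\theta)^2}{\sin^2\theta}-s .
\end{gather*}
The unknown is $\Delta^s$ times Teukolsky's original one and is regular at the horizon $r=r_+$. For $s=0$ we have $P=(r^2+a^2\cos^2\theta)\Box_g$. The Carter operator $\cC$ commutes with $P$.

We measure time by the hyperboloidal function of \cite{macedo},
\[ \tau=v-h(r),\qquad h(r)=2r+4M\log r. \]
Null infinity $\scri$ is reached as $r\to\infty$ with $\tau$ fixed, and the field observed there is the limit of $r\psi$.

Let $\Sigma=\{\tau=\eta(r)\}$, with $\eta\in C^\infty([r_+,\infty))$, be a spacelike hypersurface that agrees for large $r$ with a level set of $t$ or of $\tau$. We consider
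\begin{equation}\label{cauchy}
P\psi=0,\qquad \psi|_\Sigma=\psi_0,\qquad \p_\tau\psi|_\Sigma=\psi_1,\qquad \psi_0,\psi_1\in C_c^\infty([r_+,\infty)\times\Sph).
\end{equation}
This includes data on a Boyer--Lindquist slice supported in $r>r_+$, since the slice can be bent outside the support. We extend $\psi$ by zero to the past of $\Sigma$. Then
\begin{equation}\label{source}
P\psi=\delta(\tau-\eta)\,g^0+\delta'(\tau-\eta)\,g^1
\end{equation}
with $g^0,g^1\in C_c^\infty$ given explicitly in \eqref{gform}.

We write $x\wedge y=\min(x,y)$ and $x_+=\max(x,0)$. Implicit constants may depend on the data, on $M,a,s$ and on the indices in a statement, but never on $\tau$, $r$ or the frequency.

\subsection{Multipoles and Stationary Solutions}
The orthonormal harmonics $Y_{\ell m}$ of spin weight $s$ satisfy $\p_\varphi Y_{\ell m}=imY_{\ell m}$ and $\cC_0Y_{\ell m}=-(\ell+s)(\ell+1-s)Y_{\ell m}$. Here $m-s\in\mathbb Z$, and $\ell$ increases in integer steps from $\ell_0=\max(|m|,|s|)$. We write $\psi=\sum\psi_{\ell m}Y_{\ell m}$, and $\pi_{\ge N}$ is the projection onto $\ell\ge N$. Signs are chosen so that
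\begin{equation}\label{jacobi}
\begin{gathered}
\cos\theta\,Y_{\ell m}=\beta_{\ell+1}Y_{\ell+1,m}+\gamma_\ell Y_{\ell m}+\beta_\ell Y_{\ell-1,m},\\
\beta_\ell=\frac1\ell\Big(\frac{(\ell^2-m^2)(\ell^2-s^2)}{4\ell^2-1}\Big)^{1/2},\qquad \gamma_\ell=-\frac{ms}{\ell(\ell+1)},
\end{gathered}
\end{equation}
with the conventions $\beta_{\ell_0}=0$ and $\gamma_0=0$.

Fix $m$ and $L\ge\ell_0$. The \emph{coupling constants} $\alpha_{L\ell}$ are defined by $\alpha_{L,L-1}=0$, $\alpha_{LL}=1$ and
\begin{equation}\label{alpha}
(\ell-L)(\ell+L+1)\alpha_{L\ell}=-2ias\,\beta_\ell\,\alpha_{L,\ell-1}-a^2\beta_\ell\beta_{\ell-1}\,\alpha_{L,\ell-2},\qquad \ell>L.
\end{equation}
The following facts are proved in Lemmas \ref{horizon} and \ref{zeromode}. There is a unique monic polynomial $u_L(r)$ of degree $L+s$ with $P(u_LY_{Lm})=0$. For $G\in C_c^\infty([r_+,\infty))$ there is a unique smooth decaying $w(r)$ with $P(wY_{Lm})=GY_{Lm}$, and we define the \emph{moment} $Q_L(G)=\lim_{r\to\infty}r^{L+1-s}w$. If $G$ vanishes near $r_+$, then
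\begin{equation}\label{moment}
Q_L(G)=-\frac1{2L+1}\int_{r_+}^\infty u_L\,G\,\rho\,dr,\qquad \rho=\Delta^{-s}\Big(\frac{r-r_+}{r-r_-}\Big)^{2iam/(r_+-r_-)} .
\end{equation}
Finally, $u_L(r_+)=0$ exactly when $am=0$ and $s$ is a positive integer. We call this the \emph{exceptional case}.

\subsection{Symbol Classes and a Known Decay Estimate}
We write $w\in S(r^{-A})$ if $w$ is smooth on $[r_+,\infty)\times\Sph$ and $\|(r\p_r)^jw(r)\|_{H^n(\Sph)}\lesssim r^{-A}$ for all $j,n$. Apart from classical facts, our only input is the following special case of a theorem of Millet, whose operator $T_s$ is our $-P$. In it, $\Sigma_0$ is a fixed spacelike hypersurface that crosses the future horizon and is a level set of $t$ for large $r$.

\begin{theorem}[{\cite[Theorem 1.1]{millet}}]\label{input}
Let $P\psi=0$ in the future of $\Sigma_0$, with Cauchy data in $S(r^{-3})$. Then for all $j\ge0$ and $\epsilon>0$,
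\[ |\p_\tau^j\psi|\lesssim r^{-1+\epsilon}\tau^{-3/4-j}\qquad\text{for large $\tau$ and all } r\ge r_+ . \]
\end{theorem}

By stationarity the same holds for any time translate of $\Sigma_0$. Trapping, superradiance and mode stability enter our argument only through this estimate.

\subsection{Statement of Main Theorems}
Set
\[ C_L=(-1)^{L-s}\,4^{L+1}\frac{(L-s)!\,(L+s)!}{(2L)!},\qquad T_L(\tau,r)=\frac1{\tau^{L+1-s}(\tau+2r)^{L+1+s}} . \]

\begin{theorem}\label{main}
Let $\psi$ solve \eqref{cauchy} and fix $m$. Let $k\ge\ell_0$ be a multipole index such that $g^0_{jm}=0$ for $j<k$ and $g^1_{jm}=0$ for $j<k-1$. (The choice $k=\ell_0$ is always allowed.) Put
\[ G_L=\alpha_{Lk}\,g^0_{km}+\alpha_{L,k-1}\,g^1_{k-1,m}\quad\text{for } L<k,\qquad G_L=g^0_{Lm}\quad\text{for } L\ge k. \]
Then for every $\ell\ge\ell_0$, all large $\tau$ and all $r\ge r_+$,
\begin{equation}\label{tail}
\psi_{\ell m}=M\sum_{L=\ell_0}^{\ell}C_L\,\alpha_{L\ell}\,Q_L(G_L)\,u_L(r)\,\p_\tau^{\,1+\ell-L+(k-L)_+}T_L+O\Big(\frac{\log\tau}{\tau}E\Big),
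\end{equation}
where
\[ E=\frac{(r\wedge\tau)^{(\ell\wedge k)+s+1}}{r\,\tau^{\ell+k+3}} . \]
Each term of the sum is $O(E)$. In the exceptional case, \eqref{tail} also holds at $r=r_+$ with $u_L(r_+)$ replaced by $\kappa_L\p_\tau$ and with the error divided by $\tau$. The constants $\kappa_L\ne0$ are given in Lemma \ref{horizon}.
\end{theorem}

We call a rate $\tau^{-n}$ \emph{sharp} at a radius $r$, for a linear space of data, if $\tau^n\psi_{\ell m}(\tau,r)$ converges to a linear functional of the data that is not identically zero. The rate is then exact for all data outside a hyperplane. At $\scri$ we use $r\psi_{\ell m}$ instead. The first corollary is the corrected law of Hod, and the second is the law of Barack and Ori.

\begin{corollary}\label{hodlaw}
Let $a\ne0$ and consider data $\psi_0=0$, $\psi_1=w(r)Y_{\ell'm}$. If $s=0$, assume that $\ell-\ell'$ is even, since otherwise $\psi_{\ell m}=0$ by reflection symmetry. Put
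\[ k=\begin{cases}\ell'-2&\text{if }\ell'\ge\ell_0+2,\\ \ell'-1&\text{if }\ell'=\ell_0+1\text{ and }ms\ne0,\\ \ell'&\text{otherwise.}\end{cases} \]
Then $\psi_{\ell m}$ decays at the rate $\tau^{-n}$, where
\[ n=\begin{cases}\ell+k+3&\text{at fixed }r>r_+,\text{ and at }r_+\text{ outside the exceptional case},\\ \ell+k+4&\text{at }r_+\text{ in the exceptional case},\\ \max(\ell,k)+2-s&\text{at }\scri.\end{cases} \]
These rates are sharp at $r_+$, at $\scri$, and at all but finitely many radii in between.
\end{corollary}

\begin{corollary}\label{bolaw}
Let $a\ne0$ and $\ell\ge|s|$. Put $k=1$ if $s=0$ and $\ell$ is odd, and $k=|s|$ otherwise. Every solution of \eqref{cauchy} satisfies
\[ |\pi_{\ge\ell}\psi|\lesssim r^{-1}\tau^{-\ell-k-3}(r\wedge\tau)^{k+s+1} \]
for large $\tau$. For the component $\psi_{\ell m}$ with $m=s$, the rate $\tau^{-\ell-k-3}$ is sharp at $r_+$ and at all but finitely many other radii, and the rate $\tau^{-\ell-2+s}$ is sharp at $\scri$.
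\end{corollary}

A smooth function of $\xi>0$ is \emph{polyhomogeneous at $0$} if it has an asymptotic expansion, which may be differentiated, in terms $\xi^n(\log\xi)^j$. Here the integers $n$ are bounded below, and finitely many $j\ge0$ occur for each $n$. At infinity we use $1/\xi$ in place of $\xi$.

\begin{theorem}\label{complete}
Let $\psi$ solve \eqref{cauchy}. For every $K$, the function $r\psi$ differs by $O(\tau^{-K})$, uniformly on $[r_+,\infty)\times\Sph$, from a finite sum of terms
\[ \tau^{-n}(\log\tau)^j\,U(r)\,\Theta(r/\tau)\,Y_{\ell m}. \]
Here $n$ and $j\ge 0$ are integers, $U\in C^\infty([r_+,\infty))$ is polyhomogeneous at infinity, and $\Theta$ is polyhomogeneous at $0$ and at infinity. Both $\psi$ on compact sets of radii and $r\psi$ at $\scri$ have complete asymptotic expansions in $\tau^{-n}(\log\tau)^j$. On compact sets, the coefficient of $\tau^{-n}(\log\tau)^j$ contains only multipoles $\ell\le n-3-|s|$.
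\end{theorem}

For $s=0$ the last sentence confirms an expectation stated in \cite{aag}. To compare constants with that paper, let $s=0$ and $q_0=MQ_0(g^0_{00})/\sqrt{4\pi}$. Then \eqref{tail} gives $\psi\sim-8q_0\tau^{-3}$ at fixed $r$ and $r\psi\sim-2q_0\tau^{-2}$ at $\scri$, and the term $L=0$ contributes $\frac83\sqrt{\pi/5}\,a^2q_0\tau^{-4}$ to $r\psi_{20}$ at $\scri$. These values agree with \cite[Theorem 1.1]{aag}. At fixed $r$ we get $\psi_{20}\sim\frac{64}3\sqrt{\pi/5}\,a^2q_0\tau^{-5}$, where the preprint version of that theorem has $-\frac{16}3$ in place of $\frac{64}{3}$. Our value is the one for which $\cC_0\psi$ cancels $a^2\sin^2\theta\,\p_\tau^2\psi$ in the $\ell=2$ part of the equation.

\subsection{Argument Summary}
We take the Laplace transform in $\tau$, with dual variable $z$. By Theorem \ref{input}, only its singularity at $z=0$ matters.

Multipoles above a large order $N$ are treated together. On them the zero resolvent can be applied many times, which writes the solution as a high time derivative of another solution. This gives any prescribed rate of decay once $N$ is large.

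Each remaining multipole is, up to a negligible error, a finite combination of spheroidal modes with coefficients holomorphic in $z$. This is the decomposition used by Hod. Each mode continues to a disc cut along $z<0$, and as in Leaver's work \cite{leaver} the tail comes from the jump across the cut. We compute the jump in the region $r\approx|z|^{-1}$. There the flat outgoing solution is a terminating series and has no jump. The first correction has a jump given by a residue, in which the rotation cancels and only the mass remains.

\medskip
\noindent\underline{Outline of the Paper}
\begin{itemize}
\item Section 2: Write $P$ in hyperboloidal coordinates.
\item Section 3: Take the Laplace transform, separate variables, and solve at the horizon.
\item Section 4: Invert the stationary operator, uniformly in the multipole.
\item Section 5: Compute the singularity of each spheroidal mode at $z=0$.
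\item Section 6: Show that high multipoles decay quickly.
\item Section 7: Return to the time domain and prove the theorems and corollaries.
\end{itemize}

\section{Coordinate Change}

In the coordinates $(\tau,r,\theta,\varphi)$ the old $\p_r$ becomes $\p_r-h'\p_\tau$. Hence $P=P_0+P_1\p_\tau+P_2\p_\tau^2$, where
\begin{equation}\label{P012}
\begin{aligned}
P_0&=\Delta\p_r^2+\big((1-s)\Delta'+2a\p_\varphi\big)\p_r+\cC_0,\\
P_1&=2(r^2+a^2-\Delta h')\p_r-\Delta h''-h'\big((1-s)\Delta'+2a\p_\varphi\big)\\
&\qquad+2(1-2s)r+2a\p_\varphi-2ias\cos\theta,\\
P_2&=a^2\sin^2\theta+\Delta h'^2-2(r^2+a^2)h'.
\end{aligned}
\end{equation}
Let $P_1^\Sigma,P_2^\Sigma$ be the same expressions with $h+\eta$ in place of $h$. We have $P_2^\Sigma<0$ because $\Sigma$ is spacelike. Using $\tau-\eta$ as the time coordinate gives \eqref{source} with
\begin{equation}\label{gform}
g^0=P_1^\Sigma\psi_0+P_2^\Sigma\psi_1,\qquad g^1=P_2^\Sigma\psi_0 .
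\end{equation}

Put $x=1/r$ and $D=r\p_r$. Since $\Delta h'=2(r^2+a^2)-8M^2+4Ma^2x$, we find
\begin{equation}\label{P12}
\begin{aligned}
P_1&=-2r(D+1)+4sM-2a\p_\varphi-2ias\cos\theta+x(e_1D+e_2+e_3\p_\varphi),\\
P_2&=a^2\sin^2\theta-(2+4Mx)(8M^2-4Ma^2x)<0,
\end{aligned}
\end{equation}
where the $e_i$ are polynomials in $x$. Thus $P_1$ maps $S(r^{-A})$ to $S(r^{1-A})$ and shifts $\ell$ by at most one, while $P_2$ preserves $S(r^{-A})$ and shifts $\ell$ by at most two.

Conjugation by $r$ turns $-2r(D+1)$ into $2\p_x$. So $rPr^{-1}$ is a wave operator with smooth coefficients on $0\le x\le 1/r_+$. The function $\tau$ is a time function for it, and the horizon and $\scri=\{x=0\}$ are null outflow boundaries. For $f\in C_c^\infty(\R\times[r_+,\infty)\times\Sph)$ there is therefore a unique solution of $P\psi=f$ that vanishes for very negative $\tau$, and $r\psi$ is smooth up to both boundaries. We call it a \emph{forward solution}. Its support meets the past of any translate of $\Sigma_0$ in a compact set.

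If $\psi$ solves \eqref{cauchy}, we cut it off smoothly between two translates of $\Sigma_0$ that lie to the future of the support of the data. This gives a forward solution $\psi^c$ such that $\psi-\psi^c$ has compact support.

\section{Preliminary Results on the Resolvent}

\subsection{A Priori Bounds}
We write $\psi\in\cD^A$ if $\|\p_\tau^j\psi(\tau,r)\|_{H^n(\Sph)}\lesssim r^{-1}\la\tau\ra^{-A-j}$ for all $j,n$. The first lemma adds angular derivatives to Theorem \ref{input} and removes the loss $r^\epsilon$.

\begin{lemma}\label{apriori}
Every forward solution $\psi$ lies in $\cD^{1/2}$. Suppose also that $\psi=\p_\tau^K\tilde\psi$ in the future of a translate of $\Sigma_0$, where $P\tilde\psi=0$ and $\tilde\psi$ has data in $S(r^{-3})$. Then $\psi\in\cD^{K+1/2}$.
\end{lemma}

\begin{proof}
The first statement is the case $K=0$ of the second. Solutions with data in $S(r^{-3})$ are preserved by $\p_\tau$ and $\cC$, as one sees by solving the equation for $\p_\tau^2\tilde\psi$ on the initial surface. We have $\cC_0=\cC+2ias\cos\theta\,\p_\tau-a^2\sin^2\theta\,\p_\tau^2$. So Theorem \ref{input}, elliptic regularity on $\Sph$ and induction on $n$ give, for $\Psi=r\psi$,
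\begin{equation}\label{epsloss}
\|\p_\tau^j\Psi\|_{H^n(\Sph)}\lesssim r^\epsilon\la\tau\ra^{-K-3/4-j}.
\end{equation}
For bounded $\tau$ this follows from smoothness up to $\scri$.

By \eqref{P012} and \eqref{P12}, the equation for large $r$ reads
\[ \big(\p_r-(2+O(r^{-1}))\p_\tau+2a\Delta^{-1}\p_\varphi+O(r^{-1})\big)\p_r\Psi=\Delta^{-1}B\Psi. \]
The coefficients on the left are real functions of $r$. The operator $B$ contains only $\p_\tau$ and angular derivatives, with bounded coefficients independent of $\tau$. Let $\tau$ be large and $r\ge\tau$. We integrate along the vector field on the left, towards smaller $\tau$, until $\psi$ vanishes. The radius changes by $O(\tau)$, so
\[ \|\p_r\p_\tau^j\Psi\|_{H^n(\Sph)}\lesssim r^{-3/2}\tau . \]
Now put $b=2(K+j+2)$. For $r\le\tau^b$ use \eqref{epsloss} with $\epsilon=1/(4b)$. For $r\ge\tau^b$ integrate the last bound from $\tau^b$, which adds only $O(\tau^{-K-j-1})$.
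\end{proof}

The next lemma will select the correct solution of the radial equation at the horizon.

\begin{lemma}\label{subexp}
There is $r_1>r_+$ such that on $r_+\le r\le r_1$ every derivative of a forward solution is $O(e^{\epsilon\tau})$ for every $\epsilon>0$.
\end{lemma}

\begin{proof}
Let $X=\Delta\p_r+2(r^2+a^2-\Delta h')\p_\tau+2a\p_\varphi$, and choose $r_1$ so that $X\tau>0$ on $[r_+,r_1]$. Since $Xr\ge0$, the backward integral curves of $X$ stay in this region. For large $\tau$ and $j\ge1$, differentiating the equation shows that $(X+(j-s)\Delta')\p_r^j\psi$ is a combination of time and angular derivatives of the $\p_r^i\psi$ with $i<j$. The coefficient $(j-s)\Delta'$ is bounded below independently of $j$. By Lemma \ref{apriori}, Gronwall's inequality and induction on $j$, all derivatives of $\psi$ are $O(e^{C\tau})$ with one fixed $C$. Time and angular derivatives of $\psi$ are bounded. Interpolating in $r$ between orders $0$ and $J$ improves the bound at order $j$ to $O(e^{Cj\tau/J})$, and $J$ is arbitrary.
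\end{proof}

For $\Re z>0$ put $\hat\psi(z)=\int e^{-z\tau}\psi\,d\tau$. If $\psi$ solves \eqref{cauchy}, then
\begin{equation}\label{reseq}
(P_0+zP_1+z^2P_2)\hat\psi=e^{-z\eta}(g^0+zg^1).
\end{equation}
Thus $\hat\psi$ is the resolvent applied to the right side. By Lemma \ref{subexp} it is smooth up to $r=r_+$.

\begin{proposition}\label{laplace}
Let $\psi$ solve \eqref{cauchy}. The following hold with values in $L^2(\Sph)$, uniformly in $r$.
\begin{enumerate}
\item $r(\hat\psi-\hat\psi^c)$ is entire and locally bounded in $z$.
\item $r\hat\psi=O(|z|^{-1/2})$ for $\Re z>0$, $|z|\le1$.
\item For every $K$, $z^{K+1}r\hat\psi$ is $C^K$ up to the imaginary axis.
\item On the imaginary axis, outside any neighborhood of $0$, the function $r\hat\psi^c$ and all its derivatives are bounded and rapidly decreasing.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) holds because $\psi-\psi^c$ has compact support. For (2), split the integral for $\hat\psi^c$ at $\tau=1/|z|$ and integrate by parts once in the later piece. For (3) and (4), note that $z^{J+1}r\hat\psi^c$ is the transform of $r\p_\tau^{J+1}\psi^c=O(\la\tau\ra^{-J-3/2})$. It is therefore $C^J$ up to the imaginary axis, with bounded derivatives there, for every $J$.
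\end{proof}

\subsection{Separation of Variables}
Fix $m$. From now on $\delta>0$ is a small constant, which we decrease as needed. Only finitely many $L$ are used at any time. We use the bilinear pairing $(F,G)=\sum_\ell F_{\ell m}G_{\ell m}$. By \eqref{jacobi}, the operator
\[ \cC(z)=\cC_0-2iasz\cos\theta+a^2z^2\sin^2\theta \]
is symmetric for it. On the span of the $Y_{\ell m}$ the eigenvalues of $\cC_0$ are simple. So for $|z|<\delta$ there are holomorphic eigenvalues $\lambda_L(z)$ and eigenfunctions $Z_L(z)=\sum_\ell Z_{L\ell}(z)Y_{\ell m}$, with $Z_L(0)=Y_{Lm}$ and $(Z_L,Z_L)=1$. The spectral projection is $(\cdot,Z_L)Z_L$, and
\begin{equation}\label{eig}
\lambda_L(z)=-(L+s)(L+1-s)-2ias\gamma_Lz+O(z^2).
\end{equation}

\begin{lemma}\label{spheroidal}
\begin{enumerate}
\item The coefficient of $z^j$ in $Z_L(z)$ contains only multipoles with $|\ell-L|\le j$. For $\ell\ge L$ we have $Z_{L\ell}=z^{\ell-L}(\alpha_{L\ell}+O(z))$.
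\item For every $K$ there is a holomorphic $L^2(\Sph)$-valued function $\tilde Z(z)$ such that
\[ Y_{\ell m}=\sum_{L\le\ell+K}Z_{L\ell}(z)Z_L(z)+z^{K+1}\tilde Z(z). \]
\item If $a\ne0$ and $\ell\ge L$, then $\alpha_{L\ell}\ne0$ unless $s=0$ and $\ell-L$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $(\lambda-\cC(z))^{-1}Y_{\ell m}$ in a Neumann series. Each power of $z$ shifts the multipole by at most one, so the coefficient of $z^j$ contains only multipoles within $j$ of $\ell$. For $j\ge1$ it is a rational function of $\lambda$ which is $O(\lambda^{-2})$ at infinity, with poles only at the $\lambda_i(0)$ with $i\le\ell+j$.

Integrating around one eigenvalue gives the first claim of (1). The terms of order $z^{\ell-L}$ in the $\ell$-th component of $\cC(z)Z_L=\lambda_LZ_L$ then give the recursion \eqref{alpha}. If we integrate around all the eigenvalues with $L\le\ell+K$, the coefficients with $1\le j\le K$ contribute zero. This proves (2).

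For (3), write $\alpha_{L,L+j}=(-ia)^j\beta_{L+1}\cdots\beta_{L+j}\,t_j$. Then $t_{-1}=0$, $t_0=1$ and
\[ j(j+2L+1)t_j=2s\,t_{j-1}+t_{j-2}. \]
Hence $t_j>0$ if $s>0$, and $(-1)^jt_j>0$ if $s<0$. If $s=0$, then $t_j>0$ for even $j$.
\end{proof}

Let $p(z)$ be obtained from $P_0+zP_1+z^2P_2$ by replacing $\p_\varphi$ with $im$ and $\cC(z)$ with $\lambda_L(z)$. It has the form
\[ p(z)=\Delta\p_r^2+b\,\p_r+c,\qquad b=(1-s)\Delta'+2iam+2z(r^2+a^2-\Delta h'), \]
and $p(0)$ is the action of $P_0$ on multiples of $Y_{Lm}$. Under the hypotheses of Theorem \ref{main}, equation \eqref{reseq} and Lemma \ref{spheroidal}(1) show that $\phi_L=(\hat\psi,Z_L)$ satisfies
\begin{equation}\label{radial}
p(z)\phi_L=z^{(k-L)_+}f_L(z),\qquad f_L(0)=G_L.
\end{equation}
Here $f_L$ is holomorphic in $z$, smooth in $r$, and vanishes for $r\ge R$, for some fixed $R>r_+$.

Normalize $r_*$ so that $2r_*-h\to0$ at infinity. The Wronskian
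\begin{equation}\label{wronsk}
W[w_1,w_2]=\Delta\rho\,e^{2z(r_*-h)}(w_1w_2'-w_2w_1')
\end{equation}
is independent of $r$ where $p(z)w_1=p(z)w_2=0$. For large $r$ its weight is $r^{2-2s}e^{-2zr}r^{-4Mz}$ times a holomorphic function of $(x,z)$ that equals $1$ at $x=0$.

\subsection{Solutions at the Horizon}
Throughout we write $d=L+s$, which is a nonnegative integer, and
\[ \nu(z)=\frac{b(r_+,z)}{r_+-r_-}=1-s+\frac{2iam+2(r_+^2+a^2)z}{r_+-r_-}. \]

\begin{lemma}\label{horizon}
Let $|z|<\delta$ and $G\in C^\infty([r_+,\infty))$. The equation $p(z)w=G$ has a unique solution in $C^\infty([r_+,\infty))$ with a prescribed value of $\p_r^dw(r_+)$. It is holomorphic in $z$ if $G$ is.

Let $H(r,z)$ be the solution with $G=0$ and $\p_r^dH(r_+)=d!$. Then $u_L=H(\cdot,0)$ is a monic polynomial of degree $d$, and
\begin{equation}\label{product}
u_L(r_+)=\prod_{j=0}^{d-1}\frac{(r_+-r_-)(j+1)(j+\nu(0))}{(d-j)(j+L+1-s)}.
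\end{equation}
This vanishes only in the exceptional case. In that case $u_L$ vanishes to order exactly $s$ at $r_+$, and $H(r_+,z)=\kappa_Lz+O(z^2)$. The constant $\kappa_L\neq0$ is the product \eqref{product} with the vanishing factor $s-1+\nu(0)$ replaced by $\nu'(0)$.
\end{lemma}

\begin{proof}
The Taylor coefficients $w_j$ and $G^{(j)}(r_+)/j!$ at $r_+$ are related by
\begin{equation}\label{frob}
(r_+-r_-)(j+1)(j+\nu(z))w_{j+1}+(j-d)(j+L+1-s)w_j+z\sum_{i\le j}c_{ji}(z)w_i=\frac{G^{(j)}(r_+)}{j!},
\end{equation}
with holomorphic $c_{ji}$. Given $w_d$, the equations with $j<d$ form a system for $w_0,\dots,w_{d-1}$. At $z=0$ it is triangular with nonzero diagonal, so it is invertible for small $z$. For $j\ge d$ we have $\Re(j+\nu(z))\ge\frac12$, and \eqref{frob} determines $w_{j+1}$.

Put $\xi=r-r_+$ and subtract a long Taylor polynomial from $w$. For the remainder and its $\xi\p_\xi$ derivative we get a system $\xi\p_\xi\mathbf w=\mathbf B\mathbf w+O(\xi^J)$ with smooth $\mathbf B$. If $J>\sup_{\xi\le1}|\mathbf B|$, iteration from $\xi=0$ gives a unique solution of size $O(\xi^J)$, holomorphic in $z$. By uniqueness the resulting $w$ does not depend on $J$, so it is smooth.

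For $z=0$ and $G=0$, \eqref{frob} gives $w_{d+1}=0$ and the formula \eqref{product}. In the exceptional case $\nu(0)=1-s$. Then $w_s\ne0$ at $z=0$, and $w_i=O(z)$ for $i<s$. So the sums in \eqref{frob} are $O(z^2)$ for $j<s$, and solving downward from $j=s-1$ gives $\kappa_L$.
\end{proof}

\section{The Zero Resolvent}

We first invert $P_0$ on one multipole. For large $r$ define
\[ \tilde u_L=(2L+1)\,u_L\int_r^\infty\frac{dr'}{\Delta\rho\,u_L^2}. \]
This solves $p(0)\tilde u_L=0$, and $W[u_L,\tilde u_L]=-(2L+1)$. It is $r^{s-L-1}$ times a convergent power series in $1/r$ with constant term $1$.

\begin{lemma}\label{zeromode}
\begin{enumerate}
\item If $G\in C_c^\infty([r_+,\infty))$, then $p(0)w=G$ has a unique smooth decaying solution, which equals $Q_L(G)\tilde u_L$ for large $r$. Every smooth solution satisfies $W[u_L,w]=-(2L+1)Q_L(G)$ for large $r$. If $G$ vanishes near $r_+$, then \eqref{moment} holds.
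\item If $G\in S(r^{-A})$ is radial and $0<A<L+1-s$, then $p(0)w=G$ has a solution in $S(r^{-A})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{horizon}, smooth solutions exist and are unique up to multiples of $u_L$. In (1) we choose the multiple that removes $u_L$ at infinity. If $G$ vanishes near $r_+$, so does $W[u_L,w]$, and $W[u_L,w]'=\rho u_LG$ gives \eqref{moment}. In (2), the function
\[ -\frac1{2L+1}\Big(u_L\int_r^\infty\tilde u_L\,G\rho\,dr'+\tilde u_L\int_{2r_+}^ru_L\,G\rho\,dr'\Big) \]
solves the equation for large $r$ and has the required bounds. A smooth solution differs from it by a combination of $u_L$ and $\tilde u_L$, and we again remove $u_L$.
\end{proof}

Part (2) shows that the range of admissible decay rates grows with $L$. To sum over multipoles we need uniform bounds, and $P_0$ is not elliptic in the ergoregion. We commute with $\p_r$ and use a multiplier that does not see $m$, in the spirit of the elliptic estimates of \cite{aag}.

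\begin{proposition}\label{zerores}
Let $2\le A<N+1-s$. If $G=\pi_{\ge N}G\in S(r^{-A})$, then there is $w=\pi_{\ge N}w\in S(r^{1-A})$ with $P_0w=G$.
\end{proposition}

\begin{proof}
Take $w_{\ell m}\in S(r^{-A})$ from Lemma \ref{zeromode}(2). Fix an integer $j\ge A+2|s|$. The function $F=\p_r^jw_{\ell m}$ satisfies
\[ \Delta F''+\big((j+1-s)\Delta'+2iam\big)F'-\Lambda F=\p_r^jG_{\ell m},\qquad \Lambda=(\ell+s-j)(\ell+1-s+j). \]
Multiply by $r^n\overline{F'}$ with $n=2(A+j-1)$, take real parts and integrate. The term $2iam$ drops out, and there is no contribution from infinity. We get
\begin{multline*}
\int_{r_+}^\infty\Big[\Big((j+\tfrac12-s)r\Delta'-\tfrac n2\Delta\Big)|F'|^2+\tfrac n2\Lambda|F|^2\Big]r^{n-1}dr+\tfrac12\Lambda r_+^n|F(r_+)|^2\\
=\Re\int_{r_+}^\infty r^n\,\overline{F'}\,\p_r^jG_{\ell m}\,dr .
\end{multline*}
Since $\Delta\le r(r-M)$ and $r_+>M$, the coefficient of $|F'|^2$ is at least $(j+2-2s-A)r(r-M)\gtrsim r^2$. If $\ell\ge j-s$, then $\Lambda\ge0$. For such $\ell$ and every $J$,
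\[ \int r^{n+1}|F'|^2dr\lesssim\int r^{n-1}|\p_r^jG_{\ell m}|^2dr\lesssim\la\ell\ra^{-2J}, \]
with constants independent of $\ell$ and $m$. Integrating from infinity gives $|\p_r^iw_{\ell m}|\lesssim\la\ell\ra^{-J}r^{1-A-i}$ for $i\le j$. The finitely many remaining multipoles obey this bound by Lemma \ref{zeromode}. As $j$ and $J$ are arbitrary, $\sum w_{\ell m}Y_{\ell m}\in S(r^{1-A})$.
\end{proof}

\section{Low Frequency Analysis}

In this section $L$ and $m$ are fixed, and we find the singularity of $\phi_L$ at $z=0$. Lemma \ref{outgoing} constructs the outgoing solution, Lemma \ref{stokes} computes its jump, and Lemma \ref{Hbound} follows $H$ out to infinity. They are combined in Proposition \ref{cut}. We write $\eps_z=|z|\log(1/|z|)$.

Put $y=zr$, so that $z=xy$ and $D=y\p_y$. By \eqref{P012}, \eqref{P12} and \eqref{eig},
\begin{equation}\label{pexp}
\begin{gathered}
p(z)=p^\flat+x\big(2iamD-2MD(D-s)\big)+c_1z+a^2x^2D(D-1)+xz(e_1D+e_4)+z^2e_5,\\
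p^\flat=(D-L-s)(D+L+1-s)-2y(D+1),\qquad c_1=4sM-2iam-2ias\gamma_L .
\end{gathered}
\end{equation}
The $e_i$ are polynomials in $x$ and holomorphic in $z$. For $|y|>\frac12$ we may regard $y$ and $z$ as independent variables, with $x=z/y$. Then
\begin{equation}\label{qdef}
p(z)=p^\flat+zq+O(z^2),\qquad q=y^{-1}\big(2iamD-2MD(D-s)\big)+c_1 .
\end{equation}
The equation $p(z)(y^{-1}\Phi)=0$ takes the form
\begin{equation}\label{far}
\p_y^2\Phi+(-2+\mathfrak a\,y^{-1})\p_y\Phi+\mathfrak b\,y^{-2}\Phi=0,
\end{equation}
where $\mathfrak a,\mathfrak b$ are bounded, single valued and holomorphic for $|y|>\frac12$, $|z|<\delta$.

\begin{lemma}\label{outgoing}
Equation \eqref{far} has a bounded holomorphic solution $\Phi(y,z)$ on $|y|>\frac12$, $|\arg y|<\frac{9\pi}8$, $|z|<\delta$, with $\Phi\to1$ as $y\to\infty$. Moreover:
\begin{enumerate}
\item Every solution that is bounded as $y\to+\infty$ is a multiple of $\Phi$.
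\item The solution on $y\le-1$ with given Cauchy data at $y=-1$ is a smooth function of $1/y\in[-1,0]$. As an element of $C^\infty([-1,0])$ it is holomorphic in $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak e=\exp\int(-2+\mathfrak a/y)\,dy$. For $\vartheta\in\{0,\pm\frac{3\pi}4\}$ consider, on the half plane $\Re(e^{-i\vartheta}y)>Y$, the equation
\[ \Phi(y)=1-\int_y^\infty\!\!\int_{y_1}^\infty\frac{\mathfrak e(y_2)}{\mathfrak e(y_1)}\,\frac{\mathfrak b(y_2)}{y_2^2}\,\Phi(y_2)\,dy_2\,dy_1 . \]
The paths are rays in the direction $e^{i\vartheta/2}$. On them $|y+te^{i\vartheta/2}|\gtrsim|y|+t$, and $|\mathfrak e(y_2)/\mathfrak e(y_1)|\le e^{-|y_2-y_1|/2}$ if $Y$ is large. So the integral operator has norm $O(1/Y)$ on bounded holomorphic functions, and we obtain a solution $\Phi=1+O(1/y)$ of \eqref{far}. Repeated substitution and integration by parts give an asymptotic series in $1/y$, uniformly in $z$. By Cauchy's estimates it may be differentiated along interior rays.

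The second solution $\Phi\int\mathfrak e^{-1}\Phi^{-2}dy$ is unbounded on rays with $|\arg y|<\frac\pi2$. This proves (1). It also shows that the three solutions agree on the rays $\arg y=\pm\frac{3\pi}8$, so they patch together. The differential equation continues $\Phi$ to $|y|>\frac12$. Near $y=-\infty$, one branch of $\Phi$ and the exponentially decreasing solution $\Phi\int_{-\infty}^y\mathfrak e^{-1}\Phi^{-2}dy_1$ form a fundamental system that is holomorphic in $z$. This gives (2).
\end{proof}

Let $I(r,z)$ be the solution of $p(z)I=0$ on $r>r_+$ that equals $y^{-1}\Phi(y,z)$ for $|y|\ge1$. It is holomorphic for $0<|z|<\delta$, $|\arg z|<\frac{9\pi}8$. For $z<0$ we write $I_\pm$ for its values at $\arg z=\pm\pi$.

At fixed $y$ write $y^{-1}\Phi=I_0(y)+zI_1(y)+O(z^2)$. Solving $p^\flat I_0=0$ in powers of $1/y$ gives a terminating series. By Lemma \ref{outgoing}(1),
\begin{equation}\label{I0}
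I_0=\sum_{j=0}^{L-s}\binom{L-s}{j}\frac{(d+j)!}{2^j\,d!}\,y^{-1-j}=y^de^{2y}\big(-\tfrac12\p_y\big)^{L-s}\big(y^{-d-1}e^{-2y}\big).
\end{equation}
In particular $I_0$ is single valued. This is the form that the cancellation in \cite[Section 5]{morgan} takes here.

The flat Wronskian is $W^\flat[w_1,w_2]=y^{1-2s}e^{-2y}(w_1Dw_2-w_2Dw_1)$. It satisfies
\begin{equation}\label{flatW}
\p_yW^\flat[w_1,w_2]=y^{-2s}e^{-2y}(w_1p^\flat w_2-w_2p^\flat w_1).
\end{equation}
By the description of the weight in \eqref{wronsk},
\begin{equation}\label{compare}
W=z^{2s-1}\big(1+O(\eps_z)\big)W^\flat\qquad\text{at } r=1/|z|.
\end{equation}

\begin{lemma}\label{stokes}
For $-\delta<z<0$,
\[ W[I_+,I_-]=-8\pi iM(-1)^{d}\,4^s\frac{(L-s)!}{(L+s)!}\,z^{2s}\big(1+O(\eps_z)\big). \]
\end{lemma}

\begin{proof}
For a Laurent polynomial $w$ put $\la w\ra=\Res_{y=0}\,y^{-2s}e^{-2y}I_0w$, and let $\mu_j=\la y^jI_0\ra$. We have $p^\flat I_1=-qI_0$. Integrating \eqref{flatW} for the pair $I_0,I_1$ around $|y|=1$ gives
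\[ W^\flat[I_+,I_-]\big|_{y=-1}=2\pi i\,z\,\la qI_0\ra+O(z^2). \]

Since a derivative has no residue,
\begin{equation}\label{res1}
\la y^jDI_0\ra=\mu_{j+1}+\big(s-\tfrac{j+1}2\big)\mu_j .
\end{equation}
The function $U=y^{1-s}e^{-y}I_0$ solves $U''=\mathcal VU$ with $\mathcal V=1+2s/y+L(L+1)/y^2$. So $\mathcal V'U^2$ is the derivative of the single valued function $\mathcal VU^2-U'^2$. This gives
\begin{equation}\label{res2}
L(L+1)\mu_{-1}=-s\mu_0 .
\end{equation}
It follows that $s\gamma_L\mu_0=ms\mu_{-1}$, and hence by \eqref{res1}
\[ c_1\mu_0=4sM\mu_0-2iam(\mu_0+s\mu_{-1})=4sM\mu_0-2iam\la y^{-1}DI_0\ra. \]
Thus the terms containing $a$ cancel in $\la qI_0\ra$. Next, $p^\flat I_0=0$ says that
\[ D(D-s)I_0=\big((s-1)D+L(L+1)+s-s^2+2y(D+1)\big)I_0 . \]
With \eqref{res1} and \eqref{res2} this yields $\la y^{-1}D(D-s)I_0\ra=2\mu_1+2s\mu_0$. Altogether,
\[ \la qI_0\ra=-4M\mu_1 . \]

To evaluate $\mu_1$, use the last expression in \eqref{I0} for one factor $I_0$. The other factor becomes $y^{L+1-s}I_0$, a monic polynomial of degree $L-s$. After $L-s$ integrations by parts,
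\[ \mu_1=2^{s-L}(L-s)!\,\Res_{y=0}\big(y^{-d-1}e^{-2y}\big)=(-1)^d\,4^s\frac{(L-s)!}{(L+s)!}. \]
The lemma now follows from \eqref{compare}.
\end{proof}

Let $F(y)={}_1F_1(d+1;2L+2;2y)$. This is the entire solution of $D(D+2L+1)F=2y(D+d+1)F$ with $F(0)=1$. Equivalently, $p^\flat(y^dF)=0$.

\begin{lemma}\label{Hbound}
For $0<\sigma<\delta$ and all $r\ge r_+$,
\begin{equation}\label{Hglobal}
|u_L(r)F(-\sigma r)|+\eps_\sigma^{-1}\big|H(r,-\sigma)-u_L(r)F(-\sigma r)\big|\lesssim r^{-1}(r\wedge\sigma^{-1})^{d+1}.
\end{equation}
For $0<|z|<\delta$ and $|\arg z|\le\pi$,
\begin{equation}\label{WHI}
W[H,I]=-2^{s-L}\frac{(2L+1)!}{(L+s)!}\,z^{s-L-1}\big(1+O(\eps_z)\big).
\end{equation}
\end{lemma}

\begin{proof}
First let $r\le1/|z|$. There $Du_L=du_L+O(r^{d-1})$ and $DF,D^2F=O(|y|)$. Apply \eqref{pexp} to $u_L(r)F(zr)$, and use $p(0)u_L=0$ and the equation for $F$. Every remaining term carries a factor $x|y|=|z|$, so
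\[ p(z)(u_LF)=O(|z|r^d). \]
Write $H-u_LF=r^de$. On $[r_+,2r_+]$ we have $|e|+|De|\lesssim|z|$. On $[2r_+,1/|z|]$,
\[ |D(D+2L+1)e|\lesssim(x+|y|)(|e|+|De|)+|z|. \]
Solutions of $D(D+2L+1)e=0$ are bounded as $\log r$ increases, and $\int(x+|y|)\,dr/r\lesssim1$ on this interval. Gronwall's inequality gives
\begin{equation}\label{Hnear}
|e|+|De|\lesssim\eps_z\qquad\text{for } r\le1/|z|.
\end{equation}

This proves \eqref{Hglobal} for $r\le1/\sigma$. For $r\ge1/\sigma$ take $z=-\sigma$. The function $z^dyH$ solves \eqref{far}, and $y^{d+1}F$ solves it with parameter $0$. By \eqref{Hnear} their Cauchy data at $y=-1$ differ by $O(\eps_\sigma)$. By Lemma \ref{outgoing}(2), both are bounded on $y\le-1$ and differ there by $O(\eps_\sigma)$. Since $u_L=r^d(1+O(\sigma))$ in this region, \eqref{Hglobal} follows.

For \eqref{WHI}, evaluate at $r=1/|z|$ using \eqref{compare} and \eqref{Hnear}. This gives
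\[ W[H,I]=z^{s-L-1}\big(W^\flat[y^dF,I_0]+O(\eps_z)\big). \]
The flat Wronskian is constant, and we find its value from \eqref{I0} by letting $y\to0$.
\end{proof}

\begin{proposition}\label{cut}
For $\Re z>0$ and $|z|<\delta/2$,
\[ \phi_L(r,z)=\int_0^\delta\frac{J_L(r,\sigma)}{z+\sigma}\,d\sigma+\phi_L^{\rm reg}(r,z), \]
where $r\phi^{\rm reg}_L$ is holomorphic and bounded on $|z|<\delta/2$, uniformly in $r$. The density is
\begin{equation}\label{jump}
J_L(r,\sigma)=\frac{MC_L}{(2L+1)!}\,\sigma^{2L+1}(-\sigma)^{1+(k-L)_+}\big(Q_L(G_L)+O(\eps_\sigma)\big)H(r,-\sigma),
\end{equation}
and the $O$ term does not depend on $r$. In particular $|J_L|\lesssim r^{-1}$.
\end{proposition}

\begin{proof}
Let $V(r,z)$ be the smooth solution of \eqref{radial} with $\p_r^dV(r_+)=0$. It is holomorphic for $|z|<\delta$. All Wronskians are evaluated in $r\ge R$. By Lemma \ref{zeromode}(1),
\begin{equation}\label{WHV}
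W[H,V]=z^{(k-L)_+}\big(-(2L+1)Q_L(G_L)+O(z)\big).
\end{equation}
For small real $z>0$, the function $\phi_L$ is smooth at $r_+$, so $\phi_L-V$ is a multiple of $H$. Also $r\phi_L$ is bounded, so $\phi_L$ is a multiple of $I$ for $r\ge R$. Hence
\begin{equation}\label{formula}
\phi_L=V-\frac{W[V,I]}{W[H,I]}H,\qquad\text{and}\qquad\phi_L=\frac{W[H,V]}{W[H,I]}I\quad\text{for } r\ge R.
\end{equation}
By \eqref{WHI}, these formulas continue $\phi_L$ to $0<|z|\le\delta$, $|\arg z|\le\pi$, after we decrease $\delta$. On $R\le r\le1/|z|$ the equation has bounded coefficients in the variable $\log r$, so $|I|+|DI|\lesssim|z|^{-C}$ there. For $r\ge1/|z|$ we have $|I|\lesssim|zr|^{-1}$. Thus $|\phi_L|\lesssim r^{-1}|z|^{-C}$ for some $C$.

Let $\phi_{L,\pm}$ be the values at $z=\sigma e^{\pm i\pi}$, and define $J_L=(\phi_{L,-}-\phi_{L,+})/(2\pi i)$. The identity
\[ W[V,I_+]W[H,I_-]-W[V,I_-]W[H,I_+]=W[V,H]W[I_+,I_-] \]
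for $2\times2$ determinants gives
\begin{equation}\label{exactjump}
J_L=-\frac1{2\pi i}\,\frac{W[H,V]\,W[I_+,I_-]}{W[H,I_+]\,W[H,I_-]}\,H .
\end{equation}
Inserting \eqref{WHV}, \eqref{WHI} and Lemma \ref{stokes} yields \eqref{jump}. Then $|J_L|\lesssim r^{-1}$ by \eqref{Hglobal}.

Now apply Cauchy's formula on the annulus $\epsilon<|z'|<\delta$, cut along the negative axis. The outer circle gives $\phi_L^{\rm reg}$, and the cut gives $\int_\epsilon^\delta J_L(z+\sigma)^{-1}d\sigma$. On the inner circle we expand $(z'-z)^{-1}$ in powers of $z'$. By the polynomial bound, this contribution tends as $\epsilon\to0$ to a polynomial in $1/z$ with no constant term. As $z\downarrow0$ along the real axis, all the other terms are $O(z^{-1/2})$ by Proposition \ref{laplace}(2). So the polynomial vanishes.
\end{proof}

The last lemma of this section expands $J_L$ to all orders and is needed only for Theorem \ref{complete}. It uses the monodromy at infinity, which also underlies the series solutions of \cite{mst}.

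\begin{lemma}\label{allorders}
For every $K$, the function $rJ_L(r,\sigma)$ differs by $O(\sigma^K)$, uniformly in $r\ge r_+$, from a finite sum of terms $\sigma^n(\log\sigma)^j\,U(r)\,\mathsf F(\sigma r)$ with integers $n$ and $j\geq0$. Each term is of one of two kinds:
\begin{enumerate}
\item[(a)] $n\ge0$, $\mathsf F\in C_c^\infty([0,\infty))$, and $U\in C^\infty([r_+,\infty))$ is polyhomogeneous at infinity;
\item[(b)] $U=1$, and $\mathsf F(\xi)$ is smooth, vanishes near $0$, and is smooth in $1/\xi$ at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf Y(r,z)$ be the fundamental matrix for $(w,Dw)$ that equals the identity at $r=2r_+$, continued to complex $|r|\ge2r_+$. Its monodromy is holomorphic in $z$. At $z=0$ the monodromy is the identity, because $u_L$ and $\tilde u_L$ are single valued. So it equals $e^{2\pi iz\mathbf N(z)}$ with $\mathbf N$ holomorphic, and
\[ \mathbf Y=\mathbf Z(r,z)\,r^{z\mathbf N(z)} \]
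with $\mathbf Z$ single valued. For $|zr|\le3$, Gronwall's inequality gives $|\mathbf Z|\lesssim|r|^C$ with an integer $C$. As a function of $(x,y)$, the matrix $x^C\mathbf Z$ is therefore bounded and holomorphic for $0<|x|<x_0$, $|y|<3$, with $x_0$ small. It extends holomorphically to $x=0$. Grouping the monomials $x^iy^j$ by the value of $i\wedge j$ gives, on a smaller polydisc and for every $J$,
\[ x^C\mathbf Z=\sum_{n<J}z^n\big(\mathbf U_n(x)+\mathbf F_n(y)\big)+O(|z|^J), \]
with holomorphic $\mathbf U_n,\mathbf F_n$. We also expand $r^{z\mathbf N(z)}$ and $(H,DH)(2r_+,z)$ in powers of $z$. For bounded $r$ we simply use the Taylor series of $H$ in $z$, and we join the two expansions with a cutoff in $r$.

Take $J$ large. On $\sigma r\le2$ this expresses $(H,DH)(r,-\sigma)$ through terms $\sigma^nU(r)\mathsf F(\sigma r)$ with $n\ge0$, up to any prescribed power of $\sigma$. Let $\chi\in C_c^\infty([0,2))$ equal $1$ near $[0,1]$. Then $\chi(\sigma r)rH$ expands in terms of kind (a).

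Setting $r=1/\sigma$ shows that the Cauchy data of $H$ at $y=-1$ have complete expansions in $\sigma^n(\log\sigma)^j$. By Lemma \ref{outgoing}(2), $(1-\chi(\sigma r))rH$ then expands in terms of kind (b). Evaluation at $r=1/\sigma$ also shows that $W[H,I_\pm]$ and $W[I_+,I_-]$ have complete expansions, and $W[H,V]$ is holomorphic. By \eqref{WHI}, the leading term of $W[H,I_\pm]$ is a nonzero pure power. So the scalar factor in \eqref{exactjump} has a complete expansion. By \eqref{jump} only positive powers of $\sigma$ occur in it.
\end{proof}

\section{Pointwise Bounds for High Multipoles}

The constants in Section 5 depend on $L$ and $m$. The next proposition reduces every statement to finitely many of them. Its first step is the iteration of the zero resolvent from \cite{morgan}, expressed through time integrals as in \cite{aag}. Its second step uses the Carter operator.

\begin{proposition}\label{high}
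For every integer $K\ge1$ there is $N$ such that $\pi_{\ge N}\psi\in\cD^K$ for every forward solution $\psi$.
\end{proposition}

\begin{proof}
Let $f=P\psi$ and $N_1=2K+2+|s|$. By linearity it is enough to treat two cases.

\smallskip\noindent\textbf{Case 1: $f=\pi_{\ge N_1}f$.} Put $f_j=\frac1{j!}\int(-\tau)^jf\,d\tau$ and $w_{-1}=w_{-2}=0$. For $0\le j<K$ we solve
\[ P_0w_j=f_j-P_1w_{j-1}-P_2w_{j-2}. \]
By induction, the right side lies in $S(r^{-2(K+1-j)})$ and contains only multipoles $\ell\ge N_1-j$. So Proposition \ref{zerores} gives $w_j\in S(r^{1-2(K+1-j)})$ with the same restriction on $\ell$. Define
\[ \tilde\psi(\tau)=\int_{-\infty}^\tau\frac{(\tau-\tau')^{K-1}}{(K-1)!}\,\psi(\tau')\,d\tau'-\sum_{j<K}\frac{\tau^{K-1-j}}{(K-1-j)!}\,w_j . \]
Then $\p_\tau^K\tilde\psi=\psi$. Take a translate of $\Sigma_0$ that lies to the future of the support of $f$. In its future, $P$ maps the integral and the sum to the same function $\sum_{j<K}\tau^{K-1-j}f_j/(K-1-j)!$. So $P\tilde\psi=0$ there. On the translate, the integral vanishes for large $r$, and $\tau$ restricts to a function in $S(r)$. Thus the data of $\tilde\psi$ lie in $S(r^{-3})$, and $\psi\in\cD^K$ by Lemma \ref{apriori}.

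\smallskip\noindent\textbf{Case 2: $\pi_{\ge N_1}f=0$.} There is a nonzero polynomial $\Pi_1$ with $\Pi_1(\cC_0)f=0$. Since $\cC-\cC_0$ contains a factor $\p_\tau$, we get $\Pi_1(\cC)f=\p_\tau f^{(1)}$. Here $f^{(1)}\in C_c^\infty$ again has finitely many multipoles. After $K$ such steps we have a nonzero polynomial $\Pi$, depending only on $K$ and $s$, with $\Pi(\cC)f=\p_\tau^Kf^{(K)}$. Let $\psi^{(K)}$ be the forward solution with source $f^{(K)}$. Because $\cC$ commutes with $P$,
\[ \Pi(\cC)\psi=\p_\tau^K\psi^{(K)}\in\cD^K . \]
Write $\Pi(\cC)=\Pi(\cC_0)+\sum_{i\ge1}B_i\p_\tau^i$. The $B_i$ are angular differential operators that shift $\ell$ by at most some fixed $n_0$. Hence
\[ \Pi(\cC_0)\pi_{\ge N+n_0}\psi=\pi_{\ge N+n_0}\Big(\p_\tau^K\psi^{(K)}-\sum_{i\ge1}B_i\p_\tau^i\pi_{\ge N}\psi\Big). \]
For large $N$, the operator $\Pi(\cC_0)$ has a bounded inverse on $\pi_{\ge N}H^n(\Sph)$. So if $\pi_{\ge N}\psi\in\cD^j$ for an integer $j<K$, then $\pi_{\ge N+n_0}\psi\in\cD^{j+1}$. We start from $\psi\in\cD^0$ and apply this $K$ times.
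\end{proof}

\section{Proof of Main Theorems}

\subsection{Inverting the Laplace Transform}
Fix $\ell$, $m$ and an integer $K\ge1$, and put
\[ J(r,\sigma)=\sum_{L\le\ell+K}Z_{L\ell}(-\sigma)J_L(r,\sigma). \]
We claim that for large $\tau$,
\begin{equation}\label{inversion}
\psi_{\ell m}(\tau,r)=\int_0^\delta e^{-\sigma\tau}J(r,\sigma)\,d\sigma+O(r^{-1}\tau^{-K}).
\end{equation}
Let $\mathcal J$ denote the integral, extended by zero to $\tau<0$. Its Laplace transform is $\int_0^\delta J(z+\sigma)^{-1}d\sigma$. Near $z=0$, Lemma \ref{spheroidal}(2) gives
\[ \hat\psi_{\ell m}=\sum_{L\le\ell+K}Z_{L\ell}(z)\phi_L+z^{K+1}(\hat\psi,\tilde Z). \]
The quotient $(Z_{L\ell}(z)-Z_{L\ell}(-\sigma))/(z+\sigma)$ is holomorphic. So by Propositions \ref{cut} and \ref{laplace}, the function $r(\hat\psi^c_{\ell m}-\hat{\mathcal J})$ is $C^K$ on the imaginary axis, and its $K$-th derivative is integrable, uniformly in $r$. Both transforms are $O(|z|^{-1/2})$ near $0$. Their boundary values are therefore the Fourier transforms of $\psi^c_{\ell m}$ and $\mathcal J$. It follows that $r\tau^K(\psi^c_{\ell m}-\mathcal J)$ is bounded, which is \eqref{inversion}.

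\subsection{Proof of Theorem \ref{main}}
Take $K\ge\ell+k+6$ in \eqref{inversion}, and put $j_L=1+|\ell-L|+(k-L)_+$. Termwise integration for $\tau>2r$, followed by analytic continuation in $\tau$, gives
\[ \int_0^\infty e^{-\sigma\tau}\sigma^{2L+1}(-\sigma)^jF(-\sigma r)\,d\sigma=(2L+1)!\,\p_\tau^jT_L . \]
By \eqref{jump}, \eqref{Hglobal} and Lemma \ref{spheroidal}(1), the contribution of the index $L$ to \eqref{inversion} is bounded by a multiple of
\[ \int_0^\infty e^{-\sigma\tau}\sigma^{2L+1+j_L}\,r^{-1}(r\wedge\sigma^{-1})^{L+s+1}d\sigma\lesssim E_L:=\frac{(r\wedge\tau)^{L+s+1}}{r\,\tau^{2L+2+j_L}} . \]
For $L\le\ell$, the same results show that this contribution equals
\[ MC_L\,\alpha_{L\ell}\,Q_L(G_L)\,u_L\,\p_\tau^{j_L}T_L+O\big(\tau^{-1}\log\tau\,E_L\big). \]
Here we extended the main integral to $\sigma\geq\delta$, at a cost $O(r^{-1}e^{-\delta\tau/2})$. Finally, $1\lesssim r\wedge\tau\le\tau$ and $L-(\ell\wedge k)\le(L-\ell)_++(L-k)_+$. Hence
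\[ \frac{E_L}E=\tau^{-2(L-\ell)_+-(L-k)_+}(r\wedge\tau)^{L-(\ell\wedge k)}\lesssim\tau^{-(L-\ell)_+}. \]
So the terms with $L\le\ell$ are $O(E)$, and those with $L>\ell$ belong to the error. This proves \eqref{tail}.

In the exceptional case we use $H(r_+,-\sigma)=-\kappa_L\sigma+O(\sigma^2)$ in place of \eqref{Hglobal}. Every integrand gains a factor $-\sigma$. Since $\p_\tau^jT_L(\tau,r_+)=(1+O(\tau^{-1}))\p_\tau^j\tau^{-2L-2}$, the last statement of the theorem follows. \qed

\subsection{Proof of the Corollaries}
For the data in Corollary \ref{hodlaw}, formula \eqref{gform} gives $g^1=0$ and
\[ g^0=\big(\omega(r)-a^2\cos^2\theta\big)\,w\,Y_{\ell'm}, \]
where $\omega<0$ is the value of $P_2^\Sigma$ on the equator. By \eqref{jacobi}, the components of $\cos^2\theta\,Y_{\ell'm}$ in the multipoles $\ell'-2$ and $\ell'-1$ are $\beta_{\ell'}\beta_{\ell'-1}$ and $\beta_{\ell'}(\gamma_{\ell'}+\gamma_{\ell'-1})$, whenever these multipoles exist. So the stated $k$ is the lowest multipole of $g^0$, and $g^0_{km}$ is $w$ times a function without zeros. Theorem \ref{main} now gives the rates and the existence of the limits. It remains to show that the limits do not vanish identically. We restrict to $w$ supported in $r>r_+$. Below, $c_L$ denotes nonzero constants.

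\smallskip\noindent\textbf{Fixed radius.} Only $L\le\ell\wedge k$ contributes, and the limit is
\[ \sum_{L\le\ell\wedge k}c_L\,\alpha_{L\ell}\,\alpha_{Lk}\,u_L(r)\,Q_L(g^0_{km}). \]
The $u_L$ have different degrees, so the functionals $Q_L$ are linearly independent by \eqref{moment}. For $L=\ell\wedge k$ we have $\alpha_{L\ell}\alpha_{Lk}\ne0$ by Lemma \ref{spheroidal}(3). Hence the rate is sharp wherever the polynomial $u_{\ell\wedge k}$ is nonzero. This includes $r_+$ outside the exceptional case. In that case we argue in the same way with $\kappa_L$ in place of $u_L(r_+)$.

\smallskip\noindent\textbf{Null infinity.} If $\ell\le k$, only $L=\ell$ contributes. The limit is $c_\ell\,\alpha_{\ell k}Q_\ell(g^0_{km})$, which is a nonzero functional. If $\ell>k$, the limit is
\[ \sum_{L=k}^\ell c_L\,\alpha_{L\ell}\,Q_L(g^0_{Lm})=\int w\,\mathcal K\rho\,dr,\qquad \mathcal K=b\,\omega\,u_{\ell'}+\sum_{L=k}^\ell b_Lu_L, \]
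for some constants $b,b_L$. We must show that $\mathcal K\not\equiv0$. If $\ell<\ell'$, then $b=0$ and $b_k\ne0$, and we are done. If $\ell\ge\ell'$, then $b\ne0$. For large $r$ the function $\omega$ agrees with a rational function, and we show that $\omega u_{\ell'}$ is not a combination of the $u_L$. There are two cases.

If $\Sigma$ is a level set of $t$ for large $r$, then $\omega=a^2-(r^2+a^2)^2/\Delta$ has a pole at $r_+$. All the $u_L$ vanish there to the same order, by Lemma \ref{horizon}, so $\omega u_{\ell'}$ is not in their span. If $\Sigma$ is a level set of $\tau$ for large $r$, then $\omega$ has a double pole at $r=0$ by \eqref{P12}. Since $\Delta(0)\ne0$, the solution $u_{\ell'}$ has at most a simple zero there, so $\omega u_{\ell'}$ is not a polynomial. This proves Corollary \ref{hodlaw}.

\smallskip
For Corollary \ref{bolaw}, Proposition \ref{high} and Sobolev embedding reduce the upper bound to finitely many multipoles. For each of them we use Theorem \ref{main} with lowest index $\ell_0\ge|s|$, and the inequality $r\wedge\tau\le\tau$. This covers everything except the component $\psi_{\ell0}$ when $s=0$ and $\ell$ is odd. By reflection symmetry that component depends only on the odd multipoles of the data, so we may take the lowest index to be $1$. The limits exist by Theorem \ref{main}. They are nonzero functionals by Corollary \ref{hodlaw} with $m=s$ and $\ell'=k$. \qed

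\subsection{Proof of Theorem \ref{complete}}
By Proposition \ref{high} it suffices to treat one multipole. Insert Lemma \ref{allorders} and the Taylor series of $Z_{L\ell}$ into \eqref{inversion}. The remainder $O(\sigma^K)$ contributes $O(\tau^{-K-1})$ to $r\psi_{\ell m}$. In the other terms we extend the integral to $\sigma\ge\delta$. The error is exponentially small uniformly in $r$, because terms of kind (a) vanish there unless $r$ is bounded. After the substitution $t=\sigma\tau$ we obtain a finite combination of terms
\[ \tau^{-n-1}(\log\tau)^{j}\,U(r)\,\Theta(r/\tau),\qquad \Theta(\xi)=\int_0^\infty e^{-t}\,t^n(\log t)^i\,\mathsf F(t\xi)\,dt . \]
The Mellin transform $\int_0^\infty\xi^{\zeta-1}\Theta\,d\xi$ is the product of $\Gamma^{(i)}(n+1-\zeta)$ and the Mellin transform of $\mathsf F$. It converges for $0<\Re\zeta<1$ in case (a), and for very negative $\Re\zeta$ in case (b). Both factors continue meromorphically, with poles only at integers, and decrease rapidly on vertical lines. Shifting the contour in the inversion formula shows that $\Theta$ is polyhomogeneous at $0$ and at infinity. This proves the uniform expansion.

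Expanding $\Theta$ at $0$ gives the expansion on compact sets of radii. At $\scri$ we let $r\to\infty$ under the integral in \eqref{inversion}, which is allowed since $rJ$ is bounded. Terms of kind (a) disappear, and terms of kind (b) tend to multiples of $\sigma^n(\log\sigma)^j$. Integrating in $\sigma$ gives the expansion at $\scri$. Finally, Theorem \ref{main} shows that $\psi_{\ell m}=O(\tau^{-\ell-|s|-3})$ at fixed $r$. So the multipole $\ell$ is absent from the terms with $n<\ell+|s|+3$. \qed

\end{document}
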